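\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\mm}{\mathfrak{m}}
\renewcommand{\Re}{\mathrm{Re}\,}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\title[Moments of the characteristic polynomial of a Coulomb gas]{On the moments of the characteristic polynomial of a planar Coulomb gas for $0<\beta\le 4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

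\begin{document}

\begin{abstract}
We prove a Fisher-Hartwig formula for the two-dimensional Coulomb gas with a general regular potential, at every inverse temperature $0<\beta\leq 4$. It gives the asymptotics, including the constant term, of $\E\, e^{\sum_i f(\lambda_i)}\prod_j|P_N(z_j)|^{\gamma_j}$, where $P_N$ is the characteristic polynomial, the $z_j$ are distinct points in the bulk, and $\Re\gamma_j>-2$. For the Ginibre ensemble this is the formula conjectured by Webb and Wong, while $\beta=4$ corresponds to the Laughlin state at filling $1/2$. We deduce that $|P_N|^\gamma/\E|P_N|^\gamma$ converges to Gaussian multiplicative chaos in the whole subcritical phase. The proof combines a differential identity in the length scale with a Lee-Yang argument that identifies the gas near each singularity.
\end{abstract}

\maketitle

\section{Introduction and main results}

This article concerns the characteristic polynomial $P_N(z)=\prod_{i=1}^N(z-\lambda_i)$ of the Coulomb gas
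\begin{equation}\label{eq:law}
\Prob(d^2\lambda_1,\dots,d^2\lambda_N)\propto\prod_{i<j}|\lambda_i-\lambda_j|^\beta\prod_{i=1}^Ne^{-\frac\beta2NV(\lambda_i)}d^2\lambda_i .
\end{equation}
The Ginibre ensemble is the case $\beta=2$, $V(z)=|z|^2$. Let $\mu_V=\frac{\Delta V}{4\pi}\mathbf 1_Sd^2z$ be the equilibrium measure, $S$ its support, $c_S$ the logarithmic capacity of $S$, and $h_V(z)=\int\log|z-w|d\mu_V(w)$. We call $V$ \emph{regular} if
\begin{itemize}
\item $V$ is smooth, $\Delta V$ is bounded above, and $V(z)/\log|z|\to\infty$ as $z\to\infty$;
\item $S$ is connected with smooth boundary, and $\Delta V>0$ on $S$;
\item $V-2h_V$ exceeds its constant value on $S$ by at least $c\min(1,\mathrm{dist}(\cdot,S)^2)$ for some $c>0$.
\end{itemize}
Write $f^S$ for the bounded harmonic extension of $f|_S$ to $\C$, let $L=\log\Delta V$, and for $f,g\in C_c^\infty(\C)$ set
\[
\mm(f)=\frac1{2\pi}\Big(\frac1\beta-\frac14\Big)\int_\C\Delta f\,(\mathbf 1_S+L^S),\qquad \sigma(f,g)=\frac1{2\pi\beta}\int_\C\nabla f^S\cdot\nabla g^S,\qquad \Gamma(f)=\mm(f)+\tfrac12\sigma(f,f).
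\]
These depend only on the functions near $S$, so they also make sense without compact support. Our main result is the following.

\begin{theorem}\label{th:main}
Let $0<\beta\le4$. There is a function $C_\beta$, analytic on $\{\Re\gamma>-2\}$ and positive on $(-2,\infty)$, with the following property. Let $V$ be regular, $f\in C_c^\infty(\C)$ real, and $z_1,\dots,z_k$ distinct interior points of $S$. Put
\begin{align*}
\mathcal G_N&=e^{N\int fd\mu_V+\Gamma(f)}\prod_{i<j}\Big(\frac{|z_i-z_j|}{c_S}\Big)^{-\frac{\gamma_i\gamma_j}\beta}\prod_{j=1}^k\Big(\frac{Nc_S^2\Delta V(z_j)}4\Big)^{\frac{\gamma_j^2}{4\beta}}\\
&\quad\times\prod_{j=1}^k\exp\Big(\gamma_j\Big[Nh_V(z_j)+\Big(\frac1\beta-\frac14\Big)\big(L(z_j)-L^S(\infty)\big)-\frac{f(z_j)-f^S(\infty)}\beta\Big]\Big).
\end{align*}
Then, uniformly on compact subsets of $\{\Re\gamma>-2\}^k$,
\[
\lim_{N\to\infty}\frac1{\mathcal G_N}\E\Big[e^{\sum_if(\lambda_i)}\prod_{j=1}^k|P_N(z_j)|^{\gamma_j}\Big]=\prod_{j=1}^kC_\beta(\gamma_j).
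\]
\end{theorem}

Together with estimates obtained along the way, this connects the gas with the Liouville measure.

\begin{theorem}\label{th:gmc}
Let $0<\beta\le4$, let $V$ be regular, and let $0<\gamma<2\sqrt\beta$. The measures
\[
\M_N(d^2z)=\frac{|P_N(z)|^\gamma}{\E|P_N(z)|^\gamma}d^2z
\]
converge in law, for the vague topology on the interior of $S$, to the Gaussian multiplicative chaos $\M=e^{\gamma\mathfrak h(z)-\frac{\gamma^2}2\E\mathfrak h(z)^2}d^2z$. Here $\mathfrak h$ is the centered Gaussian field with covariance $\frac1\beta\log\frac{c_S}{|z-w|}$.
\end{theorem}

We next describe the background, comment on the results and their proofs, and give the plan of the article.

\subsection{Motivation -- Fisher-Hartwig asymptotics without determinants}
Webb and Wong \cite{WW} treated one singularity in the Ginibre ensemble by Riemann-Hilbert methods. In our notation, they found that $C_2(\gamma)=(2\pi)^{\gamma/4}/G(1+\frac\gamma2)$, with $G$ the Barnes function. They conjectured the Ginibre case of Theorem \ref{th:main}, predicted a version for general potentials, and asked for convergence to multiplicative chaos. After further special cases \cite{DS}, Bourgade, Dubach, Hartung and Keles \cite{BDHK} used Ward identities to prove the formula with real exponents, as well as convergence to chaos, for $\beta=2$ and general potentials. Cipolloni and Landon \cite{CL} obtained convergence to chaos for matrices with i.i.d.\ entries. On the circle, Fisher-Hartwig asymptotics are now known for general $\beta$ \cite{CMNN}.

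In the plane, much less is available for $\beta\neq2$. Smooth linear statistics are asymptotically Gaussian \cite{LS,BBNY}. The leading order of the maximum of $\log|P_N|-Nh_V$ was found in \cite{LLZ,Pei} through chaos measures built from a smoothed field. The obstacle to removing the smoothing is that $|P_N(z)|$ feels the particles nearest to $z$, so one has to know that the gas has a unique microscopic limit. The recent work of Boursier and Lebl\'e \cite{BL} on the fluid phase concerns $\beta\le2$, and we do not use it. We know of no earlier version of either theorem in the literature for $\beta\ne2$.

\subsection{Comments about Theorems \ref{th:main} and \ref{th:gmc}}
The range of $\gamma$ in Theorem \ref{th:gmc} is the whole subcritical phase; see \cite{Ber} for the construction of $\M$. For $\beta=4$ and $V=|z|^2$, \eqref{eq:law} is the squared modulus of the bosonic Laughlin function, and Theorem \ref{th:main} with $\gamma_j=2$ gives the norms of its quasi-hole states. We express $C_\beta$ through the infinite-volume gas in \eqref{eq:C}, but have no closed formula unless $\beta=2$.

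We do not prove the theorems for $\beta>4$. The restriction enters only through Proposition \ref{pr:unique}, the uniqueness of the minimizer of the free energy, and both theorems hold at any $\beta$ where the minimizer is unique. Uniqueness is expected to fail for large $\beta$, where the gas is believed to crystallize.

To prove uniqueness we write the Boltzmann weight as a square. For $\beta\le4$ each factor generates a stable polynomial. We then allow a few particles to appear in only one of the two factors. Their fugacity behaves like the magnetic field of a ferromagnet, and we show that there is no spontaneous magnetization. The models for this are the monomer-dimer theory of Heilmann and Lieb \cite{HL}, the Ising model arguments of \cite{LML,Lebo}, and the use of defects in counting perfect matchings \cite{JSV} and common bases of matroids. The order parameter is that of Girvin and MacDonald \cite{GM}. At larger scales we rely on the transport method and local laws of \cite{LS,AS,Ser}.

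\subsection{Outline of the article}
Section \ref{sec:gas} collects the known estimates we need. In Section \ref{sec:DI} we derive a differential identity for screening the singularities at a varying distance. Section \ref{sec:local} identifies the microscopic limit. We integrate the identity in Section \ref{sec:int} and prove Theorem \ref{th:gmc} in Section \ref{sec:gmc}. Supporting proofs are in two appendices.

\section{The Coulomb gas and its local laws}\label{sec:gas}

In this section and the next, $\beta>0$ is arbitrary and $N$ is large. We work with the blown-up configuration $X=\{\sqrt N\lambda_i\}$, also viewed as a counting measure, and the blown-up background $\mu$, of mass $N$ and density $\mu(x)=\mu_V(x/\sqrt N)$. Put $\xi=X-\mu$ and $\xi(\varphi)=\int\varphi\,d\xi$. Functions of $z$ are identified with functions of $x=\sqrt Nz$, so that $\mm,\sigma,\Gamma$ apply to both. The law of $X$ is proportional to $e^{-\beta F(X,\mu)-X(\zeta)}$, where $\zeta=0$ on $\sqrt NS$ and
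\[
F(X,\nu)=-\frac12\iint_{x\neq y}\log|x-y|\,d(X-\nu)(x)\,d(X-\nu)(y).
\]

Fix a compact set $K$ in the interior of $S$ and $0<\delta<\mathrm{dist}(K,\partial S)/20$, and let $T=\delta\sqrt N$. Below, $a\in\sqrt NK$ and $1\le r\le T$. An \emph{$(a,r)$-bump of size $\eta$} is a smooth function or vector field $\varphi$ supported in the disk $D(a,2r)$, with $\|\nabla^j\varphi\|_\infty\le C_j\eta r^{-j}$ for all $j\ge0$. Constants may depend on the $C_j$. We view vector fields as complex functions and write
\[
q_u(x,y)=\frac{u(x)-u(y)}{x-y},\qquad \xi^{(2)}(k)=\iint_{x\ne y}\Re k(x,y)\,d\xi(x)d\xi(y).
\]

The following facts come from \cite{LS,AS,Ser,RS}. Appendix \ref{app:gas} gives the precise sources.

\begin{proposition}\label{pr:known}
Let $V$ be regular.

{\rm(i)} If $f$ is a fixed smooth real function of $z$ with at most logarithmic growth, then $\E e^{\xi(f)}\to e^{\Gamma(f)}$. These expectations are uniformly bounded over families of $f$ that are bounded in $C^\infty_{\rm loc}$ and obey a common growth bound.

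{\rm(ii)} There are random variables $\En=\En_{a,r}\ge r^2+X(D(a,4r))$ with $\log\E e^{c\En}\le Cr^2$ and the following properties. If $\varphi$ vanishes at infinity and $\Delta\varphi$ is an $(a,r)$-bump of size $r^{-2}$, then
\begin{equation}\label{eq:lin}
|\xi(\varphi)|\le C\En/r.
\end{equation}
If $u$ is an $(a,r)$-bump of size $\eta r$ with $\eta\le c$, then
\begin{equation}\label{eq:quad}
|\xi^{(2)}(q_u)|\le C\eta\En,\qquad |\xi^{(2)}(q_u^2)|+|\xi^{(2)}(\log(1+q_u)-q_u)|\le C\eta^2\En.
\end{equation}

{\rm(iii)} If $\varphi$ is a real $(a,r)$-bump of size $1$ and $|t|\le cr^2$, then
\[
\log\E e^{t\xi(\varphi)}=\Gamma(t\varphi)+O(t^2r^{-2}+r^{5/3}).
\]

{\rm(iv)} Let $z$ be an interior point of $S$, $\varrho=\mu_V(z)$, and let $\Lambda$ be a square centered at $\sqrt Nz$ with $1\ll|\Lambda|\ll N$. The empirical field $|\Lambda|^{-1}\int_\Lambda\delta_{X-x}d^2x$ satisfies a large deviation principle at speed $|\Lambda|$ with good rate function $\mathcal F^\varrho_\beta-\min\mathcal F_\beta^\varrho$.
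\end{proposition}

Here $\mathcal F_\beta^\varrho$ is the free energy of Lebl\'e and Serfaty, defined on stationary point processes of intensity $\varrho$. We only use that it depends on nothing but $\beta$ and $\varrho$, and that its minimizers have finite specific entropy, hence are locally absolutely continuous with respect to the Poisson process.

We also need a bound on correlation functions that survives the insertion of repulsive charges. Bounds of this kind are due to Thoma \cite{Tho}. A short proof is in Appendix \ref{app:gas}. Write $\Pi(X)=\prod_{i<j}|x_i-x_j|$.

\begin{lemma}\label{le:dens}
Consider any number of particles with probability density proportional to $\Pi(X)^\beta\prod_iw(x_i)$, where $\log w+A|x|^2$ is subharmonic. The correlation functions satisfy
\begin{equation}\label{eq:dens}
\rho_k(x_1,\dots,x_k)\le C^k\prod_{i<j}\min(1,|x_i-x_j|)^\beta,\qquad C=C(\beta,A).
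\end{equation}
In particular $\E\prod_i(1+u(x_i))\le\exp(C\int u)$ for $u\ge0$.
\end{lemma}

\section{The Ward identity and the differential identity}\label{sec:DI}

Let $\varphi$ be a real bump, possibly zero, and $v$ a bump vector field with $\dv(\mu v)=\Delta\varphi/2\pi\beta$. Put $\mu_t=\mu-t\Delta\varphi/2\pi\beta$. Completing the square gives
\begin{equation}\label{eq:square}
\beta F(X,\mu)-t\xi(\varphi)=\beta F(X,\mu_t)-\tfrac{t^2}2\sigma(\varphi,\varphi).
\end{equation}
The flow $\Phi_t$ of the time-dependent field $\mu v/\mu_t$ pushes $\mu$ to $\mu_t$. Changing variables, we get for a function $\Theta$ of the configuration
\begin{equation}\label{eq:transport}
\E\big[e^{t\xi(\varphi)}\Theta(X)\big]=e^{\frac{t^2}2\sigma(\varphi,\varphi)}\E\Big[e^{\frac\beta2\xi^{(2)}(\log(1+q_{\Phi_t-\mathrm{id}}))+X(\log\det\nabla\Phi_t)}\Theta(\Phi_tX)\Big].
\end{equation}
The derivative at $t=0$ is the Ward identity
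\begin{equation}\label{eq:ward}
\E[\xi(\varphi)\Theta]=\E[A_v\Theta+\partial_v\Theta],\qquad A_v=\tfrac\beta2\xi^{(2)}(q_v)+X(\dv v),\qquad\partial_v=\sum_iv(x_i)\cdot\nabla_{x_i}.
\end{equation}
The term $A_v$ is nearly deterministic. The argument for this goes back to \cite{LS}.

\begin{lemma}\label{le:aniso}
Let $\varphi$ be a real $(a,r)$-bump of size $1$ and $v=\nabla\varphi/(2\pi\beta\mu)$. Then
\[
\log\E\exp\big(cr^{11/6}|A_v-\mm(\varphi)|\big)\le Cr^{5/3}.
\]
Moreover $\|A_v-\mm(\varphi)\|_q\le C_qr^{-1/6}$ and $\|\xi(\varphi)\|_q\le C_q$ for every $q<\infty$, the norms being those of $L^q(\Prob)$.
\end{lemma}

\begin{proof}
For $|t|\le cr^2$, the field $\Phi_t-\mathrm{id}-tv$ is a bump of size $t^2r^{-3}$. By \eqref{eq:quad}, the exponent inside the right-hand expectation in \eqref{eq:transport} is $tA_v+O(t^2r^{-4}\En)$. Taking $\Theta=1$ and using Cauchy-Schwarz and Proposition \ref{pr:known}(ii),(iii),
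\[
\log\E e^{\frac t2(A_v-\mm(\varphi))}\le C(t^2r^{-2}+r^{5/3}).
\]
The choice $t=\pm cr^{11/6}$ gives the first two claims. Since $|A_v|\le C\En/r^2$, the last one follows from \eqref{eq:transport} with $t=\pm c$.
\end{proof}

Fix a smooth radial probability density supported in $\{\frac12\le|x|\le1\}$. Let $\ell_{a,r}$ be the convolution of $\ell_{a,0}=\log|\cdot-a|$ with its dilation by $r$. Then $\ell_{a,r}=\ell_{a,0}$ outside $D(a,r)$, and $-r\partial_r\ell_{a,r}$ is an $(a,r)$-bump of size $1$ whose gradient is supported in $\{r/2\le|x-a|\le r\}$.

\begin{definition}\label{def:G}
Let $z_j\in K$, $a_j=\sqrt Nz_j$, and $r_j\in\{0\}\cup[1,T]$ for $1\le j\le k$. For $2\le r\le T$ set
\[
G_r=f_*+\sum_j\gamma_j(\ell_{a_j,r_j}-\ell_{a_j,\max(r,r_j)}),\qquad f_*=f+\sum_j\gamma_j\ell_{a_j,T}.
\]
Let $G_r^\flat$ be the same function with each $\ell_{a_j,0}$ replaced by $\ell_{a_j,1}$, and let
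\[
\cI_r(\Theta)=e^{-\Gamma(G_r^\flat)}\E\big[e^{\xi(G_r)}\Theta\big].
\]
We consider two settings.
\begin{itemize}
\item[(S)] The $z_j$ are more than $10\delta$ apart, all $r_j=0$, and $\Re\gamma_j>-2$.
\item[(P)] The $z_j$ are arbitrary, the $\gamma_j$ are real, and $\gamma_j\ge0$ whenever $r_j=0$.
\end{itemize}
\end{definition}

Up to an additive constant, $f_*$ is a smooth function of $z$ that does not depend on $N$. Also $\xi(\ell_{a_j,0})=\log|P_N(z_j)|-Nh_V(z_j)$. So in setting (S), $\cI_T(1)$ is a normalization of the moment in Theorem \ref{th:main}. Lowering $r$ screens each singularity at distance $r$.

\begin{lemma}[The differential identity]\label{le:DI}
Let $\varphi_{j,r}=-r\partial_r\ell_{a_j,r}$, $v_{j,r}=\nabla\varphi_{j,r}/(2\pi\beta\mu)$, and
\[
\alpha_{j,r}=A_{v_{j,r}}-\mm(\varphi_{j,r})+\xi(v_{j,r}\cdot\nabla G_r)+\sigma(\varphi_{j,r},G_r-G_r^\flat).
\]
Then for $r\notin\{r_1,\dots,r_k\}$,
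\begin{equation}\label{eq:DI}
r\partial_r\cI_r(\Theta)=\cI_r(\cL_r\Theta),\qquad\cL_r=\sum_{j:\,r_j<r}\gamma_j(\alpha_{j,r}+\partial_{v_{j,r}}).
\end{equation}
The last term in $\alpha_{j,r}$ is $O(r^{-2})$, and it vanishes in setting {\rm(S)}.
\end{lemma}

\begin{proof}
We have $r\partial_rG_r=r\partial_rG_r^\flat=\sum_{r_j<r}\gamma_j\varphi_{j,r}$. Apply \eqref{eq:ward} to $e^{\xi(G_r)}\Theta$ and use $\partial_v\xi(G_r)=\sigma(\varphi,G_r)+\xi(v\cdot\nabla G_r)$. The singularities cause no difficulty: in (S) the fields vanish near them, and in (P) the weight $e^{G_r}$ has a locally integrable gradient. The last claim follows by integrating by parts, since $\ell_{a,0}-\ell_{a,1}$ is integrable and supported in $D(a,1)$.
\end{proof}

\section{Identifying the microscopic limit}\label{sec:local}

From now on $0<\beta\le4$. The initial condition for \eqref{eq:DI} will come from the next two propositions.

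\begin{proposition}\label{pr:unique}
For each $\varrho>0$, $\mathcal F^\varrho_\beta$ has a unique minimizer $\Q_\varrho$. These processes are dilations of one another.
\end{proposition}

\begin{proposition}\label{pr:local}
Let $z_1,\dots,z_k$ be distinct interior points of $S$, $a_j=\sqrt Nz_j$, $\varrho_j=\mu_V(z_j)$, and let $f$ be as in Proposition \ref{pr:known}{\rm(i)}. Then $(\xi(f),X-a_1,\dots,X-a_k)$ converges in law. The limit has independent components, and the limit of $X-a_j$ is $\Q_{\varrho_j}$.
\end{proposition}

For Proposition \ref{pr:unique} we are free to choose the potential. Until Section \ref{sec:translate} we take $V=\pi\varrho|z|^2$, and $\Lambda$ is the square of side $N^{1/4}$ centered at $0$.

\subsection{Adding defects}
Let $dX$ be the measure on finite configurations that equals $\frac1{n!}d^2x_1\cdots d^2x_n$ on $n$-point ones. On the Fock space $L^2(dX)$ we have the annihilation operators $(\mathsf a_x\Psi)(X)=\Psi(X\cup\{x\})$. Put $b=\beta/2\le2$ and
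\[
\psi(X)=\mathbf 1_{|X|=N}\Pi(X)^b\prod_{x\in X}e^{-\frac\beta4\pi\varrho|x|^2},\qquad \Psi(X)=Z_m^{-1/2}\int_{Y\subset\Lambda}m^{|Y|}\psi(X\cup Y)dY,
\]
where $0\le m\le1$ and $Z_m$ is chosen so that $\|\Psi\|=1$. Let $\Prob_m=\Psi^2dX$. Then $\Prob_0=\Prob$ and
\begin{equation}\label{eq:compare}
\Prob\le\frac{Z_m}{Z_0}\Prob_m.
\end{equation}
Expanding the square, $\Prob_m$ is the $X$-marginal of a law on triples $(X,Y,Y')$. We call the points of $Y$ and $Y'$ defects. Given the defects, $X$ is a gas of the type in Lemma \ref{le:dens}, so $\Prob_m$ satisfies \eqref{eq:dens}.

Let $H\in C_c^\infty$ be real, with $|H|$ and $|\Delta H|$ bounded by a fixed constant, and let $\Prob_m^H\propto e^{X(H)}\Prob_m$. For finite sets $U,U'$ define
\[
\langle U;U'\rangle=\frac{\int\Psi(X\cup U)\Psi(X\cup U')e^{X(H)}dX}{\int\Psi(X)^2e^{X(H)}dX},\qquad\tau(x)=\langle x;\emptyset\rangle,\qquad\kappa(x,y)=\langle x;y\rangle-\langle x,y;\emptyset\rangle.
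\]
The correlation functions of $\Prob_m^H$ are $\rho^H(U)=e^{U(H)}\langle U;U\rangle$. By Lemma \ref{le:dens} and Cauchy-Schwarz,
\begin{equation}\label{eq:bracket}
0\le\langle U;U'\rangle\le C^{|U|+|U'|}.
\end{equation}

A polynomial is \emph{stable} if it vanishes identically or has no zero with all variables in the open upper half-plane. Stability is preserved by products, limits, differentiation, positive rescaling or identification of variables, and substitution of real values. It is also preserved by $1-\lambda\partial_y\partial_{y'}$ for $\lambda\ge0$ \cite{LiSo,BB}. The next two lemmas are proved in Appendix \ref{app:stable}.

\begin{lemma}\label{le:stable}
For $0<b\le2$, $n\ge1$ and $x_1,\dots,x_p\in\C$, the polynomial $\sum_{|J|=n}\Pi((x_i)_{i\in J})^b\prod_{i\in J}y_i$ is stable.
\end{lemma}

Zero-free properties of this kind for $\beta$-ensembles are studied in the preprint \cite{Ind}, which also records a four-point counterexample for $b>2$. We claim no priority for Lemma \ref{le:stable}.

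\begin{lemma}\label{le:pair}
Let $p(y,y')$ be a real stable polynomial, of degree at most one in each of the variables $y_1,\dots,y_n,y'_1,\dots,y'_{n'}$, with $p(0)=1$ and coefficients bounded by $C_0$. Put $D_{ij}=-\partial_{y_i}\partial_{y_j'}\log p$. Then $D_{ij}(0)\ge0$, and every coefficient of $p(y,y')-p(y,0)p(0,y')$ has modulus at most $C(n,n',C_0)\sum_{i,j}D_{ij}(0)$.
\end{lemma}

They imply that the defects make the correlations summable.

\begin{lemma}\label{le:sum}
For $m>0$ we have $\kappa\ge0$, $\int_\Lambda\kappa(x,y)d^2y\le C/m$, and
\[
|\rho^H(U\cup\{y\})-\rho^H(U)\rho^H(y)|\le C_{|U|}\sum_{x\in U}\kappa(x,y).
\]
\end{lemma}

\begin{proof}
We claim that for any finite set $U_0$ the polynomial
\[
p(u,u')=\sum_{U,U'\subset U_0}\langle U;U'\rangle\prod_{x\in U}u_x\prod_{x\in U'}(-u_x')
\]
is stable. Approximate the integrals over $X,Y,Y'$ by Riemann sums with cells of area $\lambda$. Take as sites the set $U_0$, a grid for $X$, and a separate grid in $\Lambda$ for the defects. The generating polynomial $\mathsf g$ of $\psi$ on these sites is homogeneous and, by Lemma \ref{le:stable}, stable. Hence $\mathsf g(u)\mathsf g(-u')$ is stable. At each site of the first grid, apply $1-\lambda\partial_{u_x}\partial_{u'_x}$ and set $u_x=u'_x=0$. At each site of the second, set $u_x=-u'_x=m\lambda$. To include the tilt, replace $\lambda$ by $\lambda e^{H(x)}$ on the first grid. The result is stable and converges to a positive multiple of $p$, which proves the claim.

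Now apply Lemma \ref{le:pair} to the two groups of variables attached to $U$ and to $y$. The numbers $D_{ij}(0)$ are $\tau(x)\tau(y)-\langle x,y;\emptyset\rangle$ and $\langle x;y\rangle-\tau(x)\tau(y)$, and these two add up to $\kappa(x,y)$. This gives the first and third assertions.

In the integral defining $\tau(x)$ we always have $|Y'|=|Y|+1$. Inserting the factor $|Y'|$ in it gives $m\int_\Lambda\langle x;y\rangle d^2y$, and inserting $|Y|$ gives $m\int_\Lambda\langle x,y;\emptyset\rangle d^2y$. So $m\int_\Lambda\kappa(x,y)d^2y=\tau(x)\le C$.
\end{proof}

\subsection{The cost of the defects}
Take $H=0$. Since $\partial_m\log Z_m=2\int_\Lambda\tau$, we have $\log(Z_m/Z_0)\le Cm|\Lambda|$. It is essential to improve on this.

\begin{lemma}\label{le:cost}
$\displaystyle\lim_{m\to0}\limsup_{N\to\infty}\frac{\log(Z_m/Z_0)}{m|\Lambda|}=0$.
\end{lemma}

\begin{proof}
Let a bar denote the average over $x\in\Lambda$. It suffices to show that $\lim_{m\to0}\limsup_N\bar\tau=0$. Fix large $M$, $J$ and $r_0$. For $r\ge r_0$, let $B_x$ be the average of $\mathsf a_y$ over $y\in D(x,r)$. Let $e_1,e_2,e_3$ be the cube roots of $(Mr)^3$, and consider
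\[
\mathsf t(x)=\langle B_{x+e_1}B_{x+e_2}B_{x+e_3}\Psi,B_x^3\Psi\rangle.
\]

\emph{Lower bound.} The $B_x$ commute, and $[B_x,B_y^*]$ is a scalar in $[0,r^{-2}]$. By normal ordering and \eqref{eq:bracket}, any fixed word in these operators and their adjoints maps $\Psi$ to a vector of bounded norm. Thus by Jensen's inequality
\[
\|B_x^3\Psi\|^2\ge\langle\Psi,(B_x^*B_x)^3\Psi\rangle-Cr^{-2}\ge\langle\Psi,B_x\Psi\rangle^6-Cr^{-2}.
\]
Telescoping, and moving the remaining operators to the right of the inner product,
\[
\big|\mathsf t(x)-\|B_x^3\Psi\|^2\big|\le C\sum_i\|(B_{x+e_i}-B_x)\Psi\|.
\]
The vector-valued function $y\mapsto\mathbf 1_\Lambda(y)\mathsf a_y\Psi$ has squared $L^2$ norm at most $C|\Lambda|$. Away from $\partial\Lambda$, $(B_{x+e_i}-B_x)\Psi$ is obtained from it by a Fourier multiplier of modulus at most $C\min(Mr|p|,(r|p|)^{-1})$ at frequency $p$. The squares of these bounds sum to at most $C_M$ over dyadic $r$. By Plancherel's theorem, some $r\in[r_0,2^Jr_0]$ therefore satisfies
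\begin{equation}\label{eq:lower}
\bar{\mathsf t}\ge\bar\tau^6-Cr_0^{-2}-C_MJ^{-1/2}-o(1)\qquad(N\to\infty).
\end{equation}

\emph{Upper bound.} Call $Y$ good at $x$ if $\phi_Y=\sum_{y\in Y}\log|\cdot-y|$ is within $1$ of an affine function on $D(x,2Mr)$. By Taylor's formula, this holds if $Y$ avoids $D(x,4Mr)$ and
\[
(Mr)^2\Big|\sum_{y\in Y}(x-y)^{-2}\Big|+(Mr)^3\sum_{y\in Y}|x-y|^{-3}\le c.
\]
Use the weak $(1,1)$ bound for the Beurling transform on the first sum and Markov's inequality on the second. The set of $x$ at which $Y$ is bad then has area at most $C(Mr)^2|Y|$. Also, $|Y|$ has mean $m\int_\Lambda\tau\le Cm|\Lambda|$.

Split $\Psi=\Psi^{\rm good}_x+\Psi_x^{\rm bad}$ accordingly. Then $\|\Psi_x^{\rm bad}\|^2\le\langle\Psi_x^{\rm bad},\Psi\rangle$, which is the probability that $Y$ is bad at $x$. Lemma \ref{le:dens} applies to the mixture $(\Psi_x^{\rm bad})^2$, so three annihilation operators increase the norm of $\Psi_x^{\rm bad}$ by a bounded factor. Replacing $\Psi$ by $\Psi_x^{\rm good}$ in $\mathsf t(x)$ thus changes $\bar{\mathsf t}$ by at most $CMr\sqrt m$.

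What remains is an average over $x_i\in D(x+e_i,r)$ and $y_i\in D(x,r)$ of integrals of
\[
\psi(X\cup Y\cup\{x_1,x_2,x_3\})\,\psi(X\cup Y'\cup\{y_1,y_2,y_3\}),
\]
with $Y$ and $Y'$ good. Exchanging $x_i$ and $y_1$ does not affect the interaction with $X$ or with the potential. It multiplies this product by
\[
e^{b(\phi_Y-\phi_{Y'})(y_1)-b(\phi_Y-\phi_{Y'})(x_i)}\prod_{j\ne i}\Big|\frac{y_1-x_j}{x_i-x_j}\Big|^b\prod_{l=2,3}\Big|\frac{x_i-y_l}{y_1-y_l}\Big|^b.
\]
The point $y_1$ lies in the triangle $x_1x_2x_3$, so any affine function is at least as large at $y_1$ as at some vertex. For that $i$, the factor is at least $cM^{2b}$. The integrand is hence at most $CM^{-\beta}$ times the sum of the three exchanged integrands, whose integrals are bounded by \eqref{eq:bracket}. We conclude that
\[
\bar{\mathsf t}\le CM^{-\beta}+CM2^Jr_0\sqrt m.
\]
Compare this with \eqref{eq:lower}, and let $N\to\infty$, then $m\to0$, then $J,r_0\to\infty$, and finally $M\to\infty$.
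\end{proof}

\subsection{Uniqueness of the minimizer}

\begin{proof}[Proof of Proposition \ref{pr:unique}]
Average the law of $X-x$ under $\Prob_m$ over $x\in\Lambda$. By \eqref{eq:dens} we can let $N\to\infty$ and then $m\to0$ along subsequences. This gives a point process $\Q_*$, which again satisfies \eqref{eq:dens}. We show that every minimizer $\Q$ equals $\Q_*$.

Fix a real $g\in C_c^\infty$ and let $W_x=e^{X(g(\cdot-x))}$. In this proof a bar denotes the average over $\Lambda'=\{x:x+\supp g\subset\Lambda\}$. Let $\epsilon>0$ and $n=\lfloor\epsilon m|\Lambda|\rfloor$. Let $H$ be a sum of at most $n$ translates of $g$ with disjoint supports. We have
\[
\partial_s\rho^{sH}(U)=U(H)\rho^{sH}(U)+\int H(y)\big(\rho^{sH}(U\cup\{y\})-\rho^{sH}(U)\rho^{sH}(y)\big)d^2y.
\]
For $U\subset\supp g$, Lemma \ref{le:sum} bounds the average of $|\rho^H(U+x)-\rho^0(U+x)|$ by $C_{|U|}\|H\|_{L^1}/(m|\Lambda|)\le C'_{|U|}\epsilon$. Expand $\E_m^HW_x$ in correlation functions. The terms are dominated by $C^l/l!$, so
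\[
\E_m^H\overline W\le\E_m\overline W+\omega(\epsilon),
\]
where $\omega(\epsilon)\to0$ as $\epsilon\to0$ and $\omega$ does not depend on $N,m,H$.

Let $\mathcal S$ be $|\Lambda'|^{-n}$ times the integral of $\prod_{i\le n}W_{x_i}$ over those $x_i\in\Lambda'$ for which the sets $x_i+\supp g$ are disjoint. Integrating one variable at a time gives, for any $M$,
\[
\E_m\mathcal S\le\big(\E_m\overline W+\omega(\epsilon)\big)^n,\qquad\mathcal S\ge\big(\overline{W\wedge M}-CM\epsilon\big)_+^n.
\]
By the lower bound in Proposition \ref{pr:known}(iv), the event $\overline{W\wedge M}\ge\E_\Q[W_0\wedge M]-\epsilon$ has $\Prob$-probability $e^{-o(|\Lambda|)}$. With \eqref{eq:compare}, this gives
\[
\E_\Q[W_0\wedge M]-\epsilon-CM\epsilon\le\Big(e^{o(|\Lambda|)}\frac{Z_m}{Z_0}\Big)^{1/n}\big(\E_m\overline W+\omega(\epsilon)\big).
\]
Let $N\to\infty$, $m\to0$, $\epsilon\to0$ and $M\to\infty$, in this order. The first factor on the right tends to $1$ by Lemma \ref{le:cost}, and $W_x$ is uniformly integrable by Lemma \ref{le:dens}. Hence
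\begin{equation}\label{eq:dom}
\E_\Q\prod_{x\in X}w(x)\le\E_{\Q_*}\prod_{x\in X}w(x)
\end{equation}
for $w=e^g$. By approximation, this extends to bounded, almost everywhere continuous $w\ge0$ that equal $1$ outside a compact set.

Fix a square, and let $j_l$ and $j_l^*$ be the densities, under $\Q$ and $\Q_*$, for seeing exactly $l$ given points in it. For distinct $y_1,\dots,y_l$ and $s\ge1$, take $w=\frac s{\pi\eta^2}\sum_i\mathbf 1_{D(y_i,\eta)}$ in the square and $w=1$ outside. On the right of \eqref{eq:dom}, configurations with two points in one disk contribute $O_s(\eta^\beta)$ by \eqref{eq:dens}. Letting $\eta\to0$ gives $s^lj_l\le s^lj_l^*+C_ls^{l-1}$ almost everywhere. So $j_l\le j_l^*$ for all $l$. Both processes have total mass one, hence $\Q=\Q_*$.

By Proposition \ref{pr:known}(iv), $\Q_\varrho$ is now the limit of the empirical field for $V=\pi\varrho|z|^2$. These gases are dilations of one another.
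\end{proof}

\subsection{Removing the spatial average}\label{sec:translate}
We return to a general $V$ and use an argument of Mermin-Wagner type; compare \cite{Leb}.

\begin{proof}[Proof of Proposition \ref{pr:local}]
Let $\Theta_y=F_0(\xi(f))\prod_jF_j(X(g_j(\cdot-a_j-y_j)))$, where $g_j\in C_c^\infty$ and the $F_j$ are smooth and bounded, with bounded derivatives. We claim that $\nabla_y\E\Theta_y\to0$ for each $y\in\C^k$. This suffices. Indeed the gradient is bounded, so $\E\Theta_0$ may then be replaced by its average over all $y_j$ in a square of any fixed side $R$. By Propositions \ref{pr:known}(iv) and \ref{pr:unique}, the average of the $j$th factor converges in probability to its $\Q_{\varrho_j}$-mean as $N\to\infty$ and then $R\to\infty$.

To prove the claim, fix $a=a_j$ and a unit vector $e$. Let $w_r$ be a divergence-free $(a,r)$-bump of size $1$ that equals $e$ on $D(a,r)$, and let $u_r=w_r\mu(a)/\mu$. Its flow preserves $\mu$, so \eqref{eq:ward} holds with $\varphi=0$. For fixed $r$, the field $u_r-w_r$ and its derivatives are $O(N^{-1/2})$. Thus for each large fixed $r$,
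\begin{equation}\label{eq:shift}
e\cdot\nabla_{y_j}\E\Theta_y=-\E\,\partial_{u_r}\Theta_y+o(1)=\E[A_{u_r}\Theta_y]+o(1).
\end{equation}
We will use the elementary identity
\begin{equation}\label{eq:Dq}
\big(u(x)\cdot\nabla_x+u(y)\cdot\nabla_y\big)q_w=q_{(u\cdot\nabla)w}-q_uq_w.
\end{equation}
Combining it with \eqref{eq:ward}, and using \eqref{eq:quad} and polarization for the errors, we get
\[
\E[A_{u_r}A_{u_{r'}}]=-\E\,\partial_{u_r}A_{u_{r'}}=\tfrac\beta2\E\,\xi^{(2)}\big(q_{w_r}q_{w_{r'}}-q_{(w_r\cdot\nabla)w_{r'}}\big)+o(1).
\]
For $r'=r$, the main term is bounded uniformly in $r$, by \eqref{eq:quad}. For $r'\ge10r$ we have $(w_r\cdot\nabla)w_{r'}=0$, and
\[
\xi^{(2)}(q_{w_r}q_{w_{r'}})=2\Re\int w_r(x)\Big(\int\frac{e-w_{r'}(y)}{(x-y)^2}d\xi(y)\Big)d\xi(x).
\]
The inner integral is $O(\En_{a,r'}/r'^3)$ by \eqref{eq:lin}, so the expectation is $O(r^2/r')$. The average of $A_{u_r}$ over $n$ sufficiently separated radii therefore has second moment at most $C/n+o(1)$. Averaging \eqref{eq:shift} over these radii proves the claim.
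\end{proof}

\section{Proof of Theorem \ref{th:main}: integrating the differential identity}\label{sec:int}

\subsection{Real exponents}

\begin{lemma}\label{le:real}
Consider setting {\rm(P)}, or setting {\rm(S)} with real $\gamma_j$. For $2\le R\le r\le T$,
\[
\log\cI_r(1)=\log\cI_R(1)+O(R^{-1/6})\qquad\text{and}\qquad\log\cI_r(1)=O(1).
\]
The bounds are uniform in the $z_j$ and $r_j$, and locally uniform in the $\gamma_j$.
\end{lemma}

\begin{proof}
For $s_0\ge2$, we can write $G_r-f_*$ as a sum of $(a_j,s)$-bumps of size $1$, one for each $j$ and each $s=2^{-i}r\ge s_0$, plus remainders supported in $D(a_j,s_0)$ with gradient $O(1/|x-a_j|)$.

First let $s_0$ be a large constant. Choose $p>1$ so that $p^2\gamma_j>-2$ whenever $r_j=0$. Apply H\"older's inequality to $e^{p\xi(G_r)}$, with exponent $p$ on the remainders, a constant exponent on $f_*$, and exponent $C\sqrt s$ on a bump of scale $s$. The first two factors are bounded, by Lemma \ref{le:dens} and Proposition \ref{pr:known}(i). Each bump contributes at most $e^{Cs}$, by \eqref{eq:lin}. So $\log\E e^{p\xi(G_r)}\le Cr$, and similarly $\E|\xi(G_r)|\le Cr$. In particular $\log\cI_2(1)=O(1)$. By convexity of $t\mapsto\log\E e^{t\xi(G_r)}$, the tilted law $\widetilde\Prob\propto e^{\xi(G_r)}\Prob$ has relative entropy at most $Cr$. Consequently
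\[
\widetilde\E\Theta\le t^{-1}\big(Cr+\log\E e^{t\Theta}\big)\qquad(t>0).
\]
With $v=v_{j,r}$ and $\varphi=\varphi_{j,r}$, Lemma \ref{le:aniso} and Proposition \ref{pr:known}(ii) now give
\[
\widetilde\E|A_v-\mm(\varphi)|\le Cr^{-1/6},\qquad\widetilde\E\En_{a,s}\le C(s^2+r).
\]

It remains to bound $\xi(v\cdot\nabla G_r)$. In setting (S), $v\cdot\nabla G_r$ is an $(a_j,r)$-bump of size $r^{-2}$, so its tilted mean is $O(1/r)$ by \eqref{eq:lin}. In setting (P), use the decomposition with $s_0=2\sqrt r$. A bump of scale $s$ contributes at most $C\En_{a_i,s}/(rs^2)$, whose tilted mean is $O(1/r)$, and $f_*$ also contributes $O(1/r)$. Since $\Delta G_r\ge-C$, Lemma \ref{le:dens} applies to $\widetilde\Prob$, so the remainders contribute at most $Cr^{-1}\int_{|x|\le s_0}|x|^{-1}d^2x=O(r^{-1/2})$.

By \eqref{eq:DI}, $r\partial_r\log\cI_r(1)=\sum_{r_j<r}\gamma_j\widetilde\E\alpha_{j,r}=O(r^{-1/6})$. Integrating finishes the proof.
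\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main} for real exponents]
Choose $\delta$ so that we are in setting (S). By Newton's theorem, there is a constant $c_1$ such that $\varphi=\ell_{a,1}-\ell_{a,R}$ has $\sigma(\varphi,\varphi)=(\log R+c_1)/\beta$ for all $R\ge2$. For fixed $R$, both $\mm(\varphi)$ and $\sigma(\varphi,f_*)$ tend to $0$ as $N\to\infty$. Set
\[
J_R(\gamma,\varrho)=R^{-\frac{\gamma^2}{2\beta}}\,\E_{\Q_\varrho}\exp\Big(\gamma\int(\ell_{0,0}-\ell_{0,R})(dX-\varrho\,d^2x)\Big).
\]
By Lemma \ref{le:dens}, $\xi(\ell_{a_j,0}-\ell_{a_j,R})$ can be approximated in $L^1$, uniformly in $N$, by statistics of smooth local functions. We also saw that $e^{\xi(G_R)}$ is bounded in $L^p$. So Proposition \ref{pr:local} gives
\[
\lim_{N\to\infty}\cI_R(1)=\prod_je^{-c_1\gamma_j^2/2\beta}J_R(\gamma_j,\varrho_j).
\]
Lemma \ref{le:real} with $k=1$ shows that $\log J_R$ is Cauchy as $R\to\infty$. Call the limit $\log J$. The same lemma then gives
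\begin{equation}\label{eq:limit}
\lim_{N\to\infty}\cI_T(1)=\prod_je^{-c_1\gamma_j^2/2\beta}J(\gamma_j,\varrho_j).
\end{equation}
As the $\Q_\varrho$ are dilations of one another, $J(\gamma,\varrho)=(\pi\varrho)^{\gamma^2/4\beta}J(\gamma,1/\pi)$. Note that $\pi\varrho_j=\Delta V(z_j)/4$.

Finally we evaluate $\Gamma(G_T^\flat)$. Write $\ell_j=\ell_{a_j,1}$. Then $\frac1{2\pi}\Delta\ell_j^S$ is the smoothed unit charge at $z_j$ minus the harmonic measure of $S$ seen from infinity. The logarithmic potential of the latter equals $\log c_S$ on $S$. Hence, for a constant $c_0$ depending only on the mollifier, and $i\neq j$,
\begin{gather*}
\sigma(\ell_i,\ell_j)=\frac1\beta\log\frac{c_S}{|z_i-z_j|},\qquad\sigma(\ell_j,\ell_j)=\frac{\log(c_S\sqrt N)+c_0}\beta,\\
\sigma(f,\ell_j)\to\frac{f^S(\infty)-f(z_j)}\beta,\qquad\mm(\ell_j)\to\Big(\frac1\beta-\frac14\Big)\big(1+L(z_j)-L^S(\infty)\big).
\end{gather*}
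Substituting into \eqref{eq:limit} gives the asserted limit, with
\begin{equation}\label{eq:C}
C_\beta(\gamma)=e^{\gamma(\frac1\beta-\frac14)+\frac{(c_0-c_1)\gamma^2}{2\beta}}\lim_{R\to\infty}J_R(\gamma,1/\pi).\qedhere
\end{equation}
\end{proof}

\subsection{Complex exponents}
For complex $\gamma_j$, the moment is smaller than the corresponding absolute moment by a power of $N$, and one application of \eqref{eq:DI} no longer suffices. We will iterate it. Throughout we are in setting (S).

\begin{lemma}\label{le:iterate}
For $n\ge1$, $q<\infty$ and $2\le s_1\le\dots\le s_n\le T$,
\[
\|\cL_{s_1}\cdots\cL_{s_n}1\|_q\le C_{n,q}\,s_n^{-1/12}s_1^{-(n-1)/12},
\]
locally uniformly in the $\gamma_j$.
\end{lemma}

\begin{proof}
By the Leibniz rule, we get a sum of products of factors $\partial_{u_1}\cdots\partial_{u_l}\alpha$, in which each of the $n$ scales is used once. Here $\alpha=\alpha_{j,r}$, the $u_i$ are fields $v_{j',s'}$ with $s'\le r$, and $u_1$ has the smallest scale among them, which we call $s$. The scale $s_n$ always belongs to an $\alpha$. So it is enough to bound each factor by $Cr^{-1/12}s^{-l/12}$ in every $L^q$.

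For $l=0$, Lemma \ref{le:aniso} and \eqref{eq:lin} give $\|\alpha\|_q\le Cr^{-1/6}$. For $l\ge1$ we show that
\begin{equation}\label{eq:crude}
\|\partial_{u_1}\cdots\partial_{u_l}\alpha\|_q\le Cs^{3-2l}/r.
\end{equation}
Let $v=v_{j,r}$ and $\En=\sum_i\En_{a_i,r}$. Let $\theta$ be a sum of $(a_i,r)$-bumps of size $1$ that equal $1$ on $D(a_i,3r/2)$. Split $\xi=\theta\xi+(1-\theta)\xi$ in $\xi^{(2)}(q_v)$. The fields $u_i$ only move particles where $\theta=1$. As a function of these particles, $\alpha$ consists of the pair terms $\Re q_v(x,y)$, for $x,y\in X\cap\supp\theta$, and one-particle terms. The latter are multiples of $\dv v$, of $v\cdot\nabla G_r$, and of the real parts of
\[
\int q_v(x,y)\theta(y)d\mu(y)\qquad\text{and}\qquad v(x)\int\frac{1-\theta(y)}{x-y}d\xi(y).
\]
Their $i$th derivatives are $O(\En r^{-2-i})$, by \eqref{eq:lin} for the last one. After applying the $l$ fields they become $O(\En r^{-3}s^{1-2l})$ and vanish outside $\supp u_1$. That set contains $O(s^2)$ particles in every $L^q$, so these terms obey \eqref{eq:crude}.

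Now consider the pair terms. If $s\ge r/8$, then by \eqref{eq:Dq} each differentiated kernel is $O(r^{-2-2l})$, and there are at most $\En^2$ pairs. If $s<r/8$, the differentiated kernel vanishes unless one point lies in $\supp u_1$ and the other in $\supp v$. These sets are at least $r/4$ apart, so $|\nabla^iq_v|\le Cr^{-2-i}$ there. We then have $O(s^2r^2)$ terms of size $O(r^{-3}s^{1-2l})$. This proves \eqref{eq:crude}, which is sufficient for $l\ge2$.

For $l=1$, let $u=u_1$, let $\varphi$ be the associated bump, and put $\Theta=\partial_u\alpha$. Applying \eqref{eq:ward} to $\alpha\overline\Theta|\Theta|^{q-2}$ with $q$ even gives
\[
\E|\Theta|^q\le\E\big[|\alpha|\,|\xi(\varphi)-A_u|\,|\Theta|^{q-1}\big]+C\E\big[|\alpha|\,|\partial_u^2\alpha|\,|\Theta|^{q-2}\big].
\]
H\"older's inequality, Lemma \ref{le:aniso} and \eqref{eq:crude} yield $\|\Theta\|_q\le Cr^{-1/6}\le C(rs)^{-1/12}$.
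\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let the $\gamma_j$ range over a compact subset of $\{\Re\gamma>-2\}$, and take $p>1$ with $p\Re\gamma_j>-2$ on it. Let $q$ be the conjugate exponent. By H\"older's inequality and Lemma \ref{le:real}, applied to $p\Re G_r$,
\[
|\cI_r(\Theta)|\le Cr^{C_0}\|\Theta\|_q.
\]
Iterating \eqref{eq:DI} $n$ times, with all integrals over $2\le s_1\le s_2\le\dots\le T$,
\[
\cI_T(1)=\sum_{l=0}^{n-1}\int\cI_2(\cL_{s_1}\cdots\cL_{s_l}1)\prod_{i\le l}\frac{ds_i}{s_i}+\int\cI_{s_1}(\cL_{s_1}\cdots\cL_{s_n}1)\prod_{i\le n}\frac{ds_i}{s_i}.
\]
For $n\ge12C_0+1$, Lemma \ref{le:iterate} bounds every term uniformly in $N$. By the evaluation of $\Gamma(G_T^\flat)$ above, the ratios in Theorem \ref{th:main} form a locally bounded family of analytic functions of $(\gamma_1,\dots,\gamma_k)$. They converge on $(-2,\infty)^k$, so by Vitali's theorem they converge locally uniformly. The case $k=1$ extends $C_\beta$ analytically, and the identity theorem identifies the limit for all $k$.
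\end{proof}

\section{Proof of Theorem \ref{th:gmc}: convergence to multiplicative chaos}\label{sec:gmc}

For $d\in\{0\}\cup[N^{-1/2},\delta]$ write $h_d(z)=\xi(\ell_{\sqrt Nz,\sqrt Nd})$. Apply Lemma \ref{le:real} in setting (P) and evaluate $\sigma$ as above. For fixed $f$, and uniformly in $z_j\in K$,
\begin{equation}\label{eq:twosided}
\E e^{\xi(f)+\sum_j\gamma_jh_{d_j}(z_j)}\asymp\prod_{i,j}\max\big(|z_i-z_j|,d_i,d_j,N^{-1/2}\big)^{-\frac{\gamma_i\gamma_j}{2\beta}},
\end{equation}
provided that $\gamma_j\ge0$ whenever $d_j=0$.

\begin{lemma}\label{le:moment}
There are $s\in(0,1)$ and $c>0$ such that $\limsup_N\E\M_N(Q)^{1+s}\le C\eta^{2+c}$ for all squares $Q\subset K$ of small side $\eta$.
\end{lemma}

\begin{proof}
Let $\vartheta=\gamma^2/\beta<4$, and let $\E_z$ denote the expectation tilted by $|P_N(z)|^\gamma$. Then $\E\M_N(Q)^{1+s}=\int_Q\E_z\M_N(Q)^sd^2z$. Split $Q$ into the sets $Q_d=\{w\in Q:d/2<|w-z|\le d\}$ for dyadic $d\in[N^{-1/2},4\eta]$, using a full disk for the smallest $d$. By \eqref{eq:twosided},
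\[
\E_z\big[\M_N(Q_d)e^{-\gamma h_d(z)}\big]\le Cd^{2+\vartheta/2},\qquad\E_ze^{t\gamma h_d(z)}\le Cd^{-\vartheta(t+t^2/2)}.
\]
H\"older's inequality with $t=s/(1-s)$ gives $\E_z\M_N(Q_d)^s\le Cd^{s(2-\frac{\vartheta}{2(1-s)})}$. The exponent is positive for small $s$, and we sum over $d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:gmc}]
We identify the limit by its behavior under shifts, in the spirit of \cite{Sha}. Take a subsequential limit in law of $\M_N$ jointly with $\xi(f)-\mm(f)$, for $f$ in a countable dense subset of $C_c^\infty(\C)$. We obtain a measure $\M_*$ and a Gaussian family with covariance $\sigma$. This family determines the field $\mathfrak h$, and hence $\M$. Let $\mathcal B$ be the $\sigma$-algebra it generates.

Let $Q,Q'\subset K$ be squares at positive distance. We use Theorem \ref{th:main} with $k=1,2$, and \eqref{eq:twosided} for dominated convergence. The constants $C_\beta$ cancel, and by the Cameron-Martin formula the quantities
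\[
\E\big[\M_N(Q)e^{\xi(f)-\mm(f)}\big]\qquad\text{and}\qquad\E\big[\M_N(Q)\M_N(Q')e^{\xi(f)-\mm(f)}\big]
\]
converge, for every $f$, to their counterparts for $\M$. Convergence of Laplace transforms gives weak convergence of the correspondingly weighted laws. Using Lemma \ref{le:moment} for the first quantity and Fatou's lemma for the second, we get
\[
\E[\M_*(Q)|\mathcal B]=\M(Q),\qquad\E[\M_*(Q)\M_*(Q')|\mathcal B]\le\M(Q)\M(Q').
\]
Divide $Q$ into squares $Q_i$ of side $\eta$, and let $Y_\eta=\sum_i\M_*(Q_i)\mathbf 1_{\M_*(Q_i)\le1}$. By Lemma \ref{le:moment}, $\sum_i\M_*(Q_i)^{1+s}\to0$ in $L^1$ as $\eta\to0$. Hence $Y_\eta\to\M_*(Q)$ in $L^1$. Treating touching squares separately,
\[
\E[Y_\eta^2|\mathcal B]\le\M(Q)^2+9\sum_i\E[\M_*(Q_i)^{1+s}|\mathcal B].
\]
So $\E[\M_*(Q)^2|\mathcal B]\le\M(Q)^2$. The conditional variance of $\M_*(Q)$ therefore vanishes, and $\M_*=\M$.
\end{proof}

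\appendix

\section{Local laws -- Proofs for Section \ref{sec:gas}}\label{app:gas}

\begin{proof}[Sources for Proposition \ref{pr:known}]
(i) For compactly supported $f\in C^4$, convergence of the Laplace transform is what is established in the proof of \cite[Theorem 1]{LS}. On the Banach space of $C^4$ functions supported in a given disk, $\sup_N\log\E e^{\xi(f)}$ is finite, convex and lower semicontinuous, hence continuous. This gives the uniform bound. By \cite[Theorem 1.12]{CHM}, $\Prob(\max_i|\lambda_i|\ge t)\le\exp(-cN\min_{|z|\ge t}V)$ for large $t$. Since $V/\log|z|\to\infty$, the part of $f$ outside a large disk has all exponential moments tending to $1$, and can be discarded.

(ii) The papers \cite{AS,Ser} use the thermal equilibrium measure $\mu_\theta$ as background. In the bulk, and in blown-up coordinates, $\mu_\theta=\mu+\frac1{2\pi\beta}\Delta\log\mu+O(N^{-2})$, and the two electric fields differ by $\beta^{-1}\nabla\log\mu_\theta=O(N^{-1/2})$; see \cite[Section 2.1]{Ser}. So the choice does not matter here.

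Let $\En$ be the local energy of \cite{AS} in a square of side $Cr$ around $a$, plus a large multiple of $r^2$ and of the number of points in it. The exponential bound is \cite[Theorem 1]{AS}. This quantity controls the squared $L^2$ norm of the truncated electric field, so the potential $h$ of $\xi$ satisfies $\|\nabla h\|_{L^1(D(a,2r))}\le C\En$. As $2\pi|\xi(\varphi)|=|\int h\Delta\varphi|$ and $\int\Delta\varphi=0$, Poincar\'e's inequality gives \eqref{eq:lin}.

Transporting both $X$ and $\mu$ by $\mathrm{id}+tu$ changes $F$ by $-\frac12\xi^{(2)}(\log(1+tq_u))$. For $|t|\le1$, the first and second derivatives of this quantity are $O(\eta\En)$ and $O(\eta^2\En)$, by \cite[Theorem 1.1]{RS} and \cite[Proposition 4.2]{Ser}. This is \eqref{eq:quad}.

(iii) Let $\mathsf K(\nu)=\int e^{-\beta F(X,\nu)}d\nu^{\otimes N}$. Suppose that $\nu$ has mass $N$ and equals $\mu_\theta$ outside a bulk square of side $O(r)$, where it is bounded above and below and has gradient $O(1/r)$. The local free energy expansion \cite[Proposition 6.4]{Ser}, \cite[Corollary 9.10]{SerL} states that
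\[
\log\frac{\mathsf K(\nu)}{\mathsf K(\mu_\theta)}=\frac\beta4\int(\nu\log\nu-\mu_\theta\log\mu_\theta)+O\big(r^{3/2}\log(2r)\big).
\]
Take $\nu=\mu_\theta-t\Delta\varphi/2\pi\beta$. As in \eqref{eq:square},
\[
\E e^{t\xi(\varphi)}=e^{t\int\varphi\,d(\mu_\theta-\mu)+\frac{t^2}2\sigma(\varphi,\varphi)}\frac{\mathsf K(\nu)}{\mathsf K(\mu_\theta)}\,\E_\nu e^{X(\log(\mu_\theta/\nu))},
\]
where $\E_\nu$ is the Gibbs expectation normalized by $\mathsf K(\nu)$. The last factor is $e^{O(t^2r^{-2}+r)}$, by the local law for the background $\nu$. The terms linear in $t$ add up to $t\mm(\varphi)+O(1)$, which gives (iii).

(iv) This is \cite[Theorem 3]{AS}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le:dens}]
The function $\rho_1(x)e^{A|x-a|^2}$ is a mixture of subharmonic functions, so
\begin{equation}\label{eq:submean}
\rho_1(a)\le C\eta^{-2}\,\E X(D(a,\eta))\qquad(0<\eta\le1).
\end{equation}
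In particular the supremum $M$ of $\rho_1$, over all admissible weights and at most $n$ particles, is finite. Conditioning on particles at $x_1,\dots,x_{k-1}$ gives another admissible weight. It remains admissible in $D(a,1)$ after division by $|\mathsf b|^\beta$, where $\mathsf b$ is the Blaschke product of that disk vanishing at the $x_i$ inside it. By the sub-mean inequality on $\partial D(a,1)$, the conditional density at $a$ is at most $e^AM\prod_i\min(1,|a-x_i|)^\beta$. This proves \eqref{eq:dens} with $C=e^AM$.

Choose a weight and a point with $\rho_1(a)\ge M/2$, and let $\nu=X(D(a,\eta))$. By \eqref{eq:submean},
\[
c\eta^4M^2\le(\E\nu)^2\le\E\nu+\E\nu(\nu-1)\le\pi\eta^2M+C\eta^{4+\beta}M^2.
\]
For a small $\eta=\eta(\beta,A)$, this bounds $M$ independently of $n$.
\end{proof}

\section{Stable polynomials -- Proofs for Section \ref{sec:local}}\label{app:stable}

\begin{proof}[Proof of Lemma \ref{le:stable}]
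By continuity we may take the $x_i$ distinct. For $b=2$, the Cauchy-Binet formula identifies the polynomial with $\det(\sum_iy_i\mathbf x_i\mathbf x_i^*)$, where $\mathbf x_i=(1,x_i,\dots,x_i^{n-1})^{\mathsf T}$, and this is stable. We lower $b$ by placing conductors among the points.

\emph{Step 1: conductors preserve stability.} Write $I(\nu,\nu')=-\iint\log|x-y|d\nu d\nu'$ and $I(\nu)=I(\nu,\nu)$. Fix an extra point $x_0$ and a small $\eta$. Let $\omega_i$ be the uniform probability measure on $\partial D(x_i,\eta)$, and $\nu_J=\sum_{i\in J}(\omega_i-\omega_0)$. Take finitely many circles whose closed disks are disjoint from each other and from the closed disks $\overline{D(x_i,\eta)}$.

In the case $b=2$, add the points of the circles as sites, by discretization. Give each circle one common variable, multiplied by positive site weights, and extract the coefficient corresponding to $n'$ particles on every circle. These operations preserve stability. Choosing the site weights to absorb all one-particle factors, we find that
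\[
\Pi((x_i)_{i\in J})^2\,\E\exp\Big(-2\sum_lI(\nu_J,\xi_l)-\sum_{l\ne l'}I(\xi_l,\xi_{l'})\Big)
\]
are the coefficients of a stable polynomial. Here the $\xi_l$ are the centered counting measures of independent CUE$(n')$ configurations on the circles.

By the strong Szeg\H o theorem, as $n'\to\infty$ each $\xi_l$ converges to the neutral Gaussian field with formal density $e^{-I(\xi_l)}$. Moreover its real Laplace transforms are bounded by the limiting ones \cite[Chapters 2 and 6]{Sim}. The quadratic form $-\sum_{l\ne l'}I(\xi_l,\xi_{l'})$ is of trace class relative to $\sum_lI(\xi_l)$, and strictly smaller than it because $I(\sum_l\xi_l)>0$. Writing the exponential of its positive part as a Gaussian average of exponentials of linear forms, we get a uniform $L^{p'}$ bound for some $p'>1$. So we may pass to the limit and evaluate the Gaussian integral. It follows that the coefficients
\begin{equation}\label{eq:cond}
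\Pi((x_i)_{i\in J})^2\exp\Big(I(\nu_J)-\min I\Big(\nu_J+\sum_l\xi_l\Big)\Big)
\end{equation}
define a stable polynomial, the minimum being over neutral charges $\xi_l$ on the circles.

\emph{Step 2: choosing the conductors.} Let $u$ be the potential of $\nu_J$ and $\|\cdot\|$ the Dirichlet norm. Then $2\pi I(\nu_J)=\|u\|^2$. The minimum in \eqref{eq:cond} is $\|\mathsf Pu\|^2/2\pi$, where $\mathsf P$ is the orthogonal projection onto functions that are constant inside each circle.

We use the coated disks of Hashin and Shtrikman \cite{HS}. On the disks $D(x_i,\eta)$, the gradient of $u$ is bounded uniformly in $\eta$. By Vitali's covering theorem we can choose finitely many disjoint, arbitrarily small disks outside these, such that each $u$ has Dirichlet integral $O(\eta^2)$ on the uncovered set. As circles we take the concentric ones of relative radius $t$, where $(1+t^2)/(1-t^2)=2/b$.

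In a small disk, $u$ is affine up to an error that is negligible as the radii tend to $0$. After rescaling, consider $u=\rho\cos\phi$ on the unit disk, in polar coordinates, and the functions
\[
\frac{\rho-t^2/\rho}{1-t^2}\cos\phi\qquad\text{and}\qquad\frac{\rho+t^2/\rho}{1+t^2}\sin\phi\qquad(t\le\rho\le1).
\]
The first agrees with $u$ on $\rho=1$, vanishes on $\rho=t$, and has $2/b$ times the energy of $u$. The rotated gradient of the second is divergence-free, has the normal component of $\nabla u$ on $\rho=1$, has no net flux through $\rho=t$, and has $b/2$ times the energy of $u$.

Patching the first functions into $u$ gives $g$ in the range of $\mathsf P$ with $\langle u,g\rangle=\|u\|^2$ and $\|g\|^2=\frac2b\|u\|^2+O(\eta^2)$. Patching the second fields into $\nabla u$ gives a field $\mathbf j$ with $\|\mathbf j\|_{L^2}^2=\frac b2\|u\|^2+O(\eta^2)$ and $\langle u,g'\rangle=\int\mathbf j\cdot\nabla g'$ for all $g'$ in the range of $\mathsf P$. These give matching lower and upper bounds, so $\|\mathsf Pu\|^2=\frac b2\|u\|^2+O(\eta^2)$.

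The exponent in \eqref{eq:cond} is therefore $(1-\frac b2)I(\nu_J)+O(\eta^2)$. Up to one-particle terms and a constant, $I(\nu_J)=-2\log\Pi((x_i)_{i\in J})$. Remove these terms by rescaling the variables, and let $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le:pair}]
Choose $c>0$ such that $|p-1|\le\frac12$ when all variables have modulus at most $3c$. Let $w$ be a real point of the cube $[-c,c]^{n+n'}$, and let $e$ be a coordinate vector, or a sum of two, in the $y$ variables. By stability, $g(t)=-\partial_{y_j'}\log p(w+te)$ has nonnegative imaginary part in the upper half-plane. It is real and analytic on $(-c,c)$, so its Nevanlinna measure $\nu$ is carried by $\{|s|\ge c\}$. From
\[
g'(0)\ge\int s^{-2}d\nu(s),\qquad g''(0)=2\int s^{-3}d\nu(s),
\]
we get $g'(0)\ge0$ and $|g''(0)|\le2g'(0)/c$.

Thus $D_{ij}\ge0$ on the cube. With $D=\sum_{i,j}D_{ij}$, polarization gives $|\partial_{y_l}D_{ij}|\le CD$, and the same holds for $\partial_{y'_l}$ by symmetry. By Gr\"onwall's lemma, $D\le CD(0)$ on the cube. Integrating twice,
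\[
|\log p(y,y')-\log p(y,0)-\log p(0,y')|\le CD(0).
\]
So the polynomial $p(y,y')-p(y,0)p(0,y')$ is $O(D(0))$ on the cube, and hence so are its coefficients.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AS} S. Armstrong and S. Serfaty, Local laws and rigidity for Coulomb gases at any temperature, Ann. Probab. 49 (2021).
\bibitem{BBNY} R. Bauerschmidt, P. Bourgade, M. Nikula and H.-T. Yau, The two-dimensional Coulomb plasma: quasi-free approximation and central limit theorem, Adv. Theor. Math. Phys. 23 (2019).
\bibitem{Ber} N. Berestycki, An elementary approach to Gaussian multiplicative chaos, Electron. Commun. Probab. 22 (2017).
\bibitem{BB} J. Borcea and P. Br\"and\'en, The Lee-Yang and P\'olya-Schur programs I, Invent. Math. 177 (2009).
\bibitem{BDHK} P. Bourgade, G. Dubach, L. Hartung and A. Keles, Fisher-Hartwig asymptotics for non-Hermitian random matrices, arXiv:2512.09123.
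\bibitem{BL} J. Boursier and T. Lebl\'e, Existence of a fluid phase for the two-dimensional one-component plasma, arXiv:2611.17174.
\bibitem{CHM} D. Chafa\"i, A. Hardy and M. Ma\"ida, Concentration for Coulomb gases and Coulomb transport inequalities, J. Funct. Anal. 275 (2018).
\bibitem{CMNN} R. Chhaibi, P.-L. M\'eliot, J. Najnudel and A. Nikeghbali, Fisher-Hartwig asymptotics and critical moments for the circular beta ensemble, arXiv:2611.02205.
\bibitem{CL} G. Cipolloni and B. Landon, Gaussian multiplicative chaos for i.i.d. matrices, arXiv:2605.29962.
\bibitem{DS} A. Dea\~no and N. Simm, Characteristic polynomials of complex random matrices and Painlev\'e transcendents, Int. Math. Res. Not. (2022).
\bibitem{GM} S. M. Girvin and A. H. MacDonald, Off-diagonal long-range order, oblique confinement, and the fractional quantum Hall effect, Phys. Rev. Lett. 58 (1987).
\bibitem{HS} Z. Hashin and S. Shtrikman, A variational approach to the theory of the effective magnetic permeability of multiphase materials, J. Appl. Phys. 33 (1962).
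\bibitem{HL} O. J. Heilmann and E. H. Lieb, Theory of monomer-dimer systems, Comm. Math. Phys. 25 (1972).
\bibitem{Ind} Independent random variables, individual eigenvalues and spacings in beta ensembles, preprint, arXiv:2612.45702.
\bibitem{JSV} M. Jerrum, A. Sinclair and E. Vigoda, A polynomial-time approximation algorithm for the permanent of a matrix with nonnegative entries, J. ACM 51 (2004).
\bibitem{LLZ} G. Lambert, T. Lebl\'e and O. Zeitouni, Law of large numbers for the maximum of the two-dimensional Coulomb gas potential, arXiv:2303.09912.
\bibitem{Leb} T. Lebl\'e, DLR equations, number-rigidity and translation-invariance for the two-dimensional one-component plasma, preprint (2024).
\bibitem{LS} T. Lebl\'e and S. Serfaty, Fluctuations of two dimensional Coulomb gases, Geom. Funct. Anal. 28 (2018).
\bibitem{Lebo} J. L. Lebowitz, Bounds on the correlations and analyticity properties of ferromagnetic Ising spin systems, Comm. Math. Phys. 28 (1972).
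\bibitem{LML} J. L. Lebowitz and A. Martin-L\"of, On the uniqueness of the equilibrium state for Ising spin systems, Comm. Math. Phys. 25 (1972).
\bibitem{LiSo} E. H. Lieb and A. D. Sokal, A general Lee-Yang theorem for one-component and multicomponent ferromagnets, Comm. Math. Phys. 80 (1981).
\bibitem{Pei} L. Peilen, On the maximum of the potential of a general two-dimensional Coulomb gas, arXiv:2403.00670.
\bibitem{RS} M. Rosenzweig and S. Serfaty, Sharp commutator estimates of all order for Coulomb and Riesz modulated energies, arXiv:2407.15650.
\bibitem{Ser} S. Serfaty, Gaussian fluctuations and free energy expansion for Coulomb gases at any temperature, Ann. Inst. Henri Poincar\'e Probab. Stat. 59 (2023).
\bibitem{SerL} S. Serfaty, Lectures on Coulomb and Riesz gases, arXiv:2407.21194.
\bibitem{Sha} A. Shamov, On Gaussian multiplicative chaos, J. Funct. Anal. 270 (2016).
\bibitem{Sim} B. Simon, Orthogonal Polynomials on the Unit Circle, Part 1, Amer. Math. Soc., 2005.
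\bibitem{Tho} E. Thoma, Overcrowding and separation estimates for the Coulomb gas, Comm. Pure Appl. Math. 77 (2024).
\bibitem{WW} C. Webb and M. D. Wong, On the moments of the characteristic polynomial of a Ginibre random matrix, Proc. Lond. Math. Soc. 118 (2019).
\end{thebibliography}

\end{document}
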